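\documentclass[11pt,reqno]{amsart}
\usepackage{enumitem}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks,citecolor=magenta,linkcolor=blue]{hyperref}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\Sec}{\operatorname{Sec}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathcal C}
\newcommand{\KK}{\mathcal K}
\newcommand{\BB}{\mathcal B}

\begin{document}

\title[Scalar curvature and flow through singularities]
{Positive scalar curvature and mean curvature flow through singularities
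in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53E10, 53C42, 53C21}
\keywords{mean curvature flow, immersed hypersurface, scalar curvature,
intermediate curvature, surgery, exotic sphere}

\begin{abstract}
Let $n\geq3$. We prove that every closed immersed $n$-dimensional
hypersurface of positive scalar curvature in hyperbolic or Euclidean space
has exactly one mean curvature flow through singularities whose spacetime
track is a $C^1$ immersed manifold. This fails if positivity is relaxed to
$\Scal>-\eps H^2$. The flow preserves, across all singularities, a family of
intrinsic conditions that contains positive $\tau$-bi-Ricci curvature,
$m$-positive Ricci curvature and positive $m$-intermediate curvature.
Immersed flows with neck surgery converge to it. For each condition in the
family we determine the closed manifolds that admit such a hypersurface
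immersion: they are the boundaries of parallelizable handlebodies with an
explicit bound on the handle indices. In particular, a simply connected
closed manifold of dimension at least five is a hypersurface of positive
scalar curvature if and only if it bounds a parallelizable manifold.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For an embedded mean-convex hypersurface, the level set flow is a canonical
continuation of mean curvature flow past singular times. Its structure is
known from the work of White \cite{Wh00,Wh03}, Haslhofer and Kleiner
\cite{HK17}, and Haslhofer and Hershkovits \cite{HH18}. Its topological
changes were recently described by Sz\'ekelyhidi \cite{Sz26} and by Bamler,
Schulze and Wang \cite{BSW26}. For an immersion, the level set flow of the
image is the wrong object, since it fattens along transverse
self-intersections. Immersed flows have instead been continued by surgery.
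Huisken and Sinestrari \cite{HS09} did this for two-convex hypersurfaces of
Euclidean space. Their construction depends on parameters and treats only
necks $\Sph^{n-1}\times\R$. The convergence theorems of Head \cite{He13} and
Lauer \cite{La13}, which remove the parameters in the limit, concern
embedded hypersurfaces.

In hyperbolic space, intrinsic curvature conditions are well suited to the
flow. Andrews and Chen \cite{AC17} showed that positive Ricci curvature
leads to a round point. Luo, Wei and Zhou \cite{LWZ26} weakened this to
positive $\tau$-bi-Ricci curvature. They constructed a terminating flow with
surgery for immersions and deduced that the manifold is a sphere or a
connected sum of copies of $\Sph^{n-1}\times\Sph^1$. These are the first two
steps of the scale of intermediate curvature conditions of Brendle, Hirsch
and Johne \cite{BHJ24}, which ends with positive scalar curvature. From the
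third step on, singularities other than necks are possible.

This paper treats the whole scale. It also replaces the flow with surgery by
a unique flow, and makes the topological conclusion necessary and
sufficient.

\subsection{Main results}

Throughout, $n\geq3$, $\kappa\geq0$, and $N$ is the simply connected space
form of dimension $n+1$ and curvature $-\kappa^2$. Fix $1\leq m\leq n-1$ and
$0\leq\tau\leq2$. For a tangent $m$-plane $V$ of a Riemannian $n$-manifold,
with orthonormal basis $v_1,\dots,v_m$, put
\begin{equation*}
 \CC_{m,\tau}(V)=\sum_{a}\Ric(v_a,v_a)-\tau\sum_{a<b}\Sec(v_a\wedge v_b).
\end{equation*}
The case $m=2$ is the $\tau$-bi-Ricci curvature of \cite{LWZ26}. The
inequality $\CC_{m,0}>0$ is $m$-positive Ricci curvature, $\CC_{m,1}$ is the
$m$-intermediate curvature, and $\CC_{m,2}$ is the Bochner curvature term on
simple $m$-forms. One has $\CC_{n-1,1}=\frac12\Scal$, and each condition
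$\CC_{m,\tau}>0$ implies $\Scal>0$. Set
\begin{equation*}
 d=d(m,\tau)=
 \begin{cases}
  m-1,&\tau<2,\\
  \min\{m,n-m\}-1,&\tau=2.
 \end{cases}
\end{equation*}

Our notion of flow assumes nothing about singularity models, noncollapsing
or the size of the singular set.

\begin{definition}\label{def:flow}
Let $X_0:M^n\to N$ be a closed immersion. A \emph{$C^1$ mean curvature flow}
from $X_0$ consists of a compact $C^1$ manifold $W$ with boundary $M$ and a
$C^1$ immersion $(F,u):W\to N\times[0,\infty)$ such that
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $F=X_0$, $u=0$ and $du\neq0$ on $M$, and $u>0$ on $W\setminus M$;
\item every point with $du\neq0$ has a neighborhood whose image is the
spacetime track of a smooth mean curvature flow.
\end{enumerate}
Its \emph{singular set} is $S=\{du=0\}$. Two flows are identified if they
differ by a diffeomorphism that is the identity on $M$.
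\end{definition}

\begin{theorem}\label{thm:flow}
Let $X_0:M^n\to N$ be a smooth closed immersion whose induced metric has
positive scalar curvature. Then there is exactly one $C^1$ mean curvature
flow from $X_0$.

If $\CC_{m,\tau}>0$ initially, then $\CC_{m,\tau}>0$ at every regular point
of every time slice. In that case every tangent flow at a singular point of
$W$ is a round cylinder $\Sph^{n-j}\times\R^j$ of multiplicity one with
$j\leq d$, and $S$ has parabolic Hausdorff dimension at most $d$.
\end{theorem}

The hypothesis is sharp in the following sense. For every $\eps>0$ there is
a closed immersion with $H>n\kappa$ and $\Scal>-\eps H^2$ from which no
$C^1$ flow starts (Proposition~\ref{prop:sharp}). In
Theorem~\ref{thm:surgery} we show that immersed flows with surgery at scale
$\eps$, of the kind used in \cite{HS09,LWZ26}, approximate the flow of
Theorem~\ref{thm:flow} with error $O(\eps)$.

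\begin{theorem}\label{thm:topology}
A closed connected $n$-manifold admits an immersion into $N$ with
$\CC_{m,\tau}>0$ if and only if it is the boundary of a compact
parallelizable manifold built from handles of index at most $d(m,\tau)$.
\end{theorem}

For $m=2$ the necessity recovers the topological conclusion of \cite{LWZ26},
including the endpoint $n=3$, $\tau=2$, where $d=0$. For larger $m$ we get a
classification in the simply connected case and an optimal differentiable
sphere theorem.

\begin{corollary}\label{cor:spheres}
Let $n\geq5$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item A closed simply connected $n$-manifold immerses in $N$ with positive
scalar curvature if and only if it bounds a compact parallelizable manifold.
\item If $2d\leq n$, the standard sphere is the only homotopy $n$-sphere
that immerses in $N$ with $\CC_{m,\tau}>0$. If $2d>n$, a homotopy $n$-sphere
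does so if and only if it bounds a compact parallelizable manifold.
\end{enumerate}
\end{corollary}

Thus an exotic $7$-sphere is a hypersurface of $\mathbb H^8$ with positive
$m$-intermediate curvature exactly when $m=5$ or $m=6$.

\subsection{Outline of the proof}

The first step is algebraic. We write $\CC_{m,\tau}$ as a nonnegative
combination of Bochner terms. Each of them has a reaction term of the right
sign, by the Cauchy--Schwarz inequality. This extends the invariant regions
of \cite{AC17,LWZ26} to all $m$.

The second step shows that $X_0$ bounds a unique immersed manifold. The idea
of building such a filling by a hyperplane sweep is Gromov's \cite{Gr91}.
You and Zhang \cite{YZ26} recently carried it out under positivity of the
first Newton transformation, using the mean convexity of the sections. We
claim no novelty for this method. We give a short covering-space proof
because we need the hyperbolic case together with uniqueness. Smooth flows
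of hypersurfaces that are assumed to bound were studied by Lambert and
M\"ader-Baumdicker \cite{LMB22}.

Existence then follows by applying the theory of \cite{Wh00,Wh03,HH18}
inside the filling. For uniqueness we show that every $C^1$ flow is a
filling, and that no superlevel set of its time function has an interior
tangent ball at a critical point. This identifies it with the level set
flow.

To pass the intrinsic condition through singularities we argue by continuity
in time. Pinching up to time $T$ bounds the Gaussian densities of the
singularities up to time $T$. The density bound forces a uniform pinching on
a full neighborhood of those singularities, including later times. The
maximum principle then applies on the regular set.

Finally, we smooth the time function as in \cite{BSW26} and check that its
level sets keep the intrinsic condition. This gives the handle
decomposition. The converse in Theorem~\ref{thm:topology} adapts the thin
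handles of Lawson and Michelsohn \cite{LM84} and Sha \cite{Sh87}, and the
convergence of surgeries follows Lauer's comparison \cite{La13}. We do not
construct a flow with finitely many surgeries when $d\geq2$, and we do not
claim that the number of singular times is finite.

\subsection{Organization of the paper}

Section~\ref{sec:algebra} treats the curvature conditions and
Section~\ref{sec:filling} the filling. Sections~\ref{sec:flow}
and~\ref{sec:preservation} prove Theorem~\ref{thm:flow}.
Section~\ref{sec:surgery} concerns flows with surgery.
Section~\ref{sec:topology} proves Theorem~\ref{thm:topology} and
Corollary~\ref{cor:spheres}.

\section{The invariant curvature regions}\label{sec:algebra}

Let $\nu$ be a unit normal, $A$ the Weingarten map,
$\lambda_1\leq\dots\leq\lambda_n$ its eigenvalues and $H$ its trace. Spheres
have $A>0$ for the outward normal, and the flow is $\partial_tX=-H\nu$. With
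the usual metric connection in the time direction (see
\cite[Section~2]{LWZ26}),
\begin{align}
 (\nabla_t-\Delta)A&=(|A|^2+n\kappa^2)A-2\kappa^2H\operatorname{Id},
 \label{eq:A}\\
 (\partial_t-\Delta)H&=(|A|^2-n\kappa^2)H.\label{eq:H}
\end{align}

By the Gauss equation, the curvature operator is diagonal in a principal
frame $e_1,\dots,e_n$, with entries $K_{ij}=\lambda_i\lambda_j-\kappa^2$.
For a set $J$ of $k$ indices put $s_J=\sum_{i\in J}\lambda_i$ and
\begin{equation*}
 E_J=\sum_{i\in J,\,j\notin J}K_{ij}=s_J(H-s_J)-k(n-k)\kappa^2.
\end{equation*}
The letter $I$ always denotes a set of $m$ indices. The value of
$\CC_{m,\tau}$ on the corresponding principal plane is
\begin{equation}\label{eq:P}
 P_I=\Bigl(1-\frac\tau2\Bigr)\sum_{i\in I}E_{\{i\}}+\frac\tau2E_I
    =P_I^0-c_{m,\tau}\kappa^2,
\end{equation}
where $c_{m,\tau}=m(n-1)-\tau\binom m2$ and
\begin{equation}\label{eq:P0}
\begin{split}
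 P_I^0&=\sum_{i\in I,\,j\notin I}\lambda_i\lambda_j
   +(2-\tau)\sum_{i<j,\ i,j\in I}\lambda_i\lambda_j\\
 &=s_IH-\Bigl(1-\frac\tau2\Bigr)\sum_{i\in I}\lambda_i^2-\frac\tau2s_I^2.
\end{split}
\end{equation}
The function $E_J/H=s_J-(s_J^2+k(n-k)\kappa^2)/H$ is concave on $\{H>0\}$.
Hence so are $P_I/H$ and $P_I^0/H$. We use freely that a convex,
permutation-invariant set of eigenvalue vectors defines a convex set of
symmetric matrices \cite{Le96}.

\begin{lemma}\label{lem:reduction}
A hypersurface has $\CC_{m,\tau}>0$ if and only if $P_I>0$ for all $I$. In
that case $\Scal>0$, and there is a global unit normal for which $H>n\kappa$
and $|A|<H$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto $V$, and write
$v_1\wedge\dots\wedge v_m=\sum\omega_Ie_I$. The Cauchy--Binet formula gives
\begin{equation*}
 \sum_I\omega_I^2=1,\qquad
 \sum_{I\ni i}\omega_I^2=\Pi_{ii},\qquad
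 \sum_{I\ni i,j}\omega_I^2=\Pi_{ii}\Pi_{jj}-\Pi_{ij}^2.
\end{equation*}
Therefore $\CC_{m,\tau}(V)=\sum_I\omega_I^2P_I$, which proves the
equivalence. Next,
\begin{equation}\label{eq:sum}
 \sum_IP_I=\left[\binom{n-1}{m-1}-\frac\tau2\binom{n-2}{m-2}\right]\Scal,
\end{equation}
and the bracket is positive. The remaining claims follow from
$\Scal=H^2-|A|^2-n(n-1)\kappa^2$ and $|A|^2\geq H^2/n$.
\end{proof}

We always use this normal. Where the curvature is large, the condition is
governed by the cone
\begin{equation*}
 \Gamma=\{A:\ H>0\text{ and }P_I^0>0\text{ for all }I\}.
\end{equation*}

\begin{lemma}\label{lem:cone}
The set $\Gamma$ is an open convex cone, and its elements have at most $d$
nonpositive eigenvalues. A matrix $A\geq0$ lies in $\Gamma$ if and only if
$\dim\ker A\leq d$. If $A\in\Gamma$ and $A'\geq A$, then $A'\in\Gamma$.
\end{lemma}

\begin{proof}
Convexity follows from the concavity of $P_I^0/H$. The second line of
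\eqref{eq:P0} shows that $s_I>0$ on $\Gamma$. When $\tau=2$ it also shows
that $H-s_I>0$. This bounds the number of nonpositive eigenvalues by $d$.

Suppose $A\geq0$ and $\dim\ker A\leq d$. Every $I$ contains an index with
$\lambda_i>0$. There is a second such index because $d\leq n-2$, and for
$\tau=2$ it can be chosen outside $I$. So $P_I^0>0$ by the first line of
\eqref{eq:P0}. In particular $\overline\Gamma$ contains all nonnegative
matrices, which gives the last claim.
\end{proof}

For $\alpha>0$ let $\KK_\alpha$ be the closure of
\begin{equation*}
 \{A:\ H>0\text{ and }P_I\geq\alpha H(\lambda_n-\lambda_1)
   \text{ for all }I\}.
\end{equation*}
For $m=2$ this is the pinching region of \cite{LWZ26}. By \eqref{eq:sum} its
elements satisfy $|A|^2+n(n-1)\kappa^2\leq H^2$. So the closure adds nothing
if $\kappa>0$, and only the origin if $\kappa=0$.

\begin{lemma}\label{lem:ode}
The set $\KK_\alpha$ is closed, convex and $O(n)$-invariant, and it is
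preserved by the reaction equation of \eqref{eq:A}.
\end{lemma}

\begin{proof}
On $\{H>0\}$ the set is cut out by the concave functions
$P_I/H-\alpha(\lambda_p-\lambda_q)$, so it is convex. Consider the equation
$\dot\lambda_i=(|A|^2+n\kappa^2)\lambda_i-2\kappa^2H$. It fixes the origin
and keeps $H$ positive. With $\mu_i=\lambda_i-H/n$, a direct calculation
gives
\begin{gather*}
 \dot K_{ij}=2|A|^2K_{ij}+2\kappa^2\bigl(|\mu|^2+n\mu_i\mu_j\bigr),\\
 \frac d{dt}\bigl[H(\lambda_p-\lambda_q)\bigr]
 =2|A|^2H(\lambda_p-\lambda_q).
\end{gather*}
Let $|J|=k$ and $\sigma=\sum_{i\in J}\mu_i=-\sum_{j\notin J}\mu_j$. Then
\begin{equation*}
 \dot E_J-2|A|^2E_J=2\kappa^2\bigl(k(n-k)|\mu|^2-n\sigma^2\bigr)\geq0,
\end{equation*}
because $|\mu|^2\geq\sigma^2/k+\sigma^2/(n-k)$. By \eqref{eq:P}, each
function $Z=P_I-\alpha H(\lambda_p-\lambda_q)$ satisfies
$\dot Z\geq2|A|^2Z$. Hence it stays nonnegative.
\end{proof}

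\section{The immersed filling}\label{sec:filling}

Let $X:M\to N$ be a closed immersion with unit normal $\nu$. We do not
assume $M$ connected. A \emph{filling over} an open set $V\subset N$ is a
manifold $W$ with boundary $X^{-1}(V)$, together with a proper map $F:W\to V$
that has invertible differential, equals $X$ on $\partial W$, and has $\nu$
as outward normal. Isomorphisms commute with $F$ and fix the boundary.
Fillings can be restricted, and can be glued over open covers of $V$. A
\emph{filling} is a compact filling over $N$. It carries the metric pulled
back from $N$.

\begin{proposition}\label{prop:filling}
If $|A|<H$ on $M$, then $X$ has a filling, which is unique up to a unique
isomorphism.
\end{proposition}

We use only the following consequences of $|A|<H$. The second fundamental
form has positive trace on $T_pM$ and on each hyperplane of $T_pM$, and so
it has at least two positive eigenvalues.

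If $\kappa>0$ we work in the Klein model. There the Euclidean second
fundamental form is a positive multiple of the hyperbolic one. Balls in this
section are Euclidean, while traces refer to the metric of $N$. Let $z$ be
the last coordinate.

Fix $y\in N$ and a small ball $B$ about $y$. Then $X^{-1}(B)$ consists of
embedded discs $M_1,\dots,M_k$ through $y$, where $k\geq0$. The disc $M_i$
divides $B$ into a closed inner side $D_i$ and a closed outer side $O_i$. A
filling over $B$ is \emph{standard} if it is the disjoint union of
$D_1,\dots,D_k$ and finitely many copies of $B$. A standard filling is also
standard over small balls about other points of $B$. Write
$B_-=B\cap\{z<z(y)\}$.

\begin{lemma}\label{lem:sides}
For every sufficiently small ball $B'$ about $y$,
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item $O_i\cap B'_-$ lies in one component of $O_i\cap B_-$;
\item $O_i\cap O_j\cap B'_-\neq\emptyset$ for all $i,j$.
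\end{enumerate}
\end{lemma}

\begin{proof}
Use affine coordinates $(x,z)$ centered at $y$.

(a) If $M_i$ is transverse to $\{z=0\}$ at $y$, then $O_i\cap\{z<0\}$ is a
quadrant in suitable local coordinates. Otherwise, near $y$, either
$O_i=\{z\leq q(x)\}$ or $O_i=\{z\geq-q(x)\}$. Here $q(0)=0$, $Dq(0)=0$, and
$D^2q(0)$ is a positive multiple of the second fundamental form. In the
first case, vertical segments join all points of $O_i\cap B_-'$ to a disc
$\{|x|\leq\rho,\ z=-\rho\}\subset O_i$.

In the second case, $O_i\cap\{z<0\}=\{-q(x)\leq z<0\}$, so it suffices to
join points of $\{q>0\}$. Near $0$, the function $q$ is strictly convex in
the directions of some two-plane. Hence $q>0$ on a connected neighborhood
$Y$ of a small circle about $0$ in this plane, say of radius $\rho$. Suppose
$q(x)>0$ and $|x|$ is much smaller than $\rho$. Choose a unit vector $e$ in
the plane with $\partial_eq(x)\geq0$. Then $q>0$ on the segment from $x$ to
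$x+\rho e\in Y$.

(b) It suffices to find points of $\{z=0\}$, arbitrarily close to $y$, that
are interior to both $O_i$ and $O_j$. Let $\phi_i$ be the restriction to
$\{z=0\}$ of a defining function that is positive on the interior of $O_i$.
At $y$, the Hessian $D^2\phi_i$ has positive trace on $\ker d\phi_i$,
whether or not $d\phi_i$ vanishes. Normalize $|d\phi_i|\in\{0,1\}$. We need
$\phi_i>0$ and $\phi_j>0$ simultaneously.

Suppose both differentials are nonzero. If they are not opposite, move along
a ray on which both are positive. If they are opposite, choose $e$ in their
common kernel with $D^2(\phi_i+\phi_j)(e,e)>0$. Then move along $te+t^2w$,
where
\begin{equation*}
 -D^2\phi_i(e,e)<2\,d\phi_i(w)<D^2\phi_j(e,e).
\end{equation*}
If only $d\phi_i$ vanishes, the nonempty open symmetric cone
$\{D^2\phi_i>0\}$ meets the half-space $\{d\phi_j>0\}$. If both vanish,
choose an orthonormal basis in which $D^2\phi_i$ has constant diagonal. Both
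Hessians are then positive on one of the basis vectors.
\end{proof}

\begin{lemma}\label{lem:standard}
Every filling over $B$ is standard. Every filling over $B_-$ agrees, over
$B'_-$, with a standard filling over $B'$. An isomorphism over $B'_-$
between standard fillings extends uniquely over $B'$.
\end{lemma}

\begin{proof}
Given a filling over $B_-$, attach a separate copy of $O_i\cap B_-$ along
$M_i\cap B_-$ for each $i$. The result has no boundary and maps to $B_-$ by
a proper local homeomorphism. Since $B_-$ is convex, it is a finite union of
sheets, each mapped homeomorphically onto $B_-$. By
Lemma~\ref{lem:sides}(a), the attached set $O_i\cap B_-'$ lies in a single
sheet. By (b) this set is nonempty, and different $i$ give different sheets.
Removing the attached sets over $B_-'$ leaves a standard filling.

The same argument works over $B$, where the $O_i$ are connected and all
contain $y$. Finally, an isomorphism extends by the identity over the
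attached sets. It is therefore the same thing as a bijection of sheets that
matches the sheets containing the $O_i$. This description holds over both
$B'_-$ and $B'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:filling}]
Let $C$ be the convex hull of $X(M)$ and let $c_0=\min_Cz$. Call a filling
over $\{z<c\}$ admissible if it is empty over $\{z<c_0\}$. The number of
preimages is locally constant off $X(M)$, and $\{z<c\}\setminus C$ is
connected. So an admissible filling lies over $C$, and a filling over $N$ is
admissible exactly when it is compact.

Consider two admissible fillings over $\{z<b\}$, and let $c<b$. By
Lemma~\ref{lem:standard}, an isomorphism over $\{z<c\}$ has a unique germ of
extension at each point of $\{z=c\}$. Since $C$ is compact, it extends over
$\{z<c+\eps\}$ for some $\eps>0$. Continuing from $c=c_0$, we find that
there is exactly one isomorphism over $\{z<b\}$. This proves uniqueness. It
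also shows that the set of $c$ for which an admissible filling exists is
closed under increasing limits.

Now take an admissible filling over $\{z<c\}$. Cover $C\cap\{z=c\}$ by
finitely many balls over which it has a standard extension. Near each point
of $\{z=c\}$ in two of these balls, there is a unique isomorphism between
the extensions that is the identity below the level $c$. By uniqueness these
isomorphisms satisfy the cocycle condition near $\{z=c\}$. After shrinking
the cover, they glue to an admissible filling over $\{z<c+\eps\}$. Hence a
filling exists over all of $N$.
\end{proof}

\section{Existence and uniqueness of the flow}\label{sec:flow}

\subsection{The mean-convex level set flow}

Let $W$ be a compact Riemannian $(n+1)$-manifold with strictly mean-convex
boundary and no closed components. Regard it as a domain in a closed
Riemannian manifold. A \emph{strict barrier} is a smooth family of compact
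domains whose boundaries move inward with speed greater than their mean
curvature. A closed subset of spacetime is a \emph{weak set flow} if it
remains disjoint from every strict barrier from which it is disjoint at the
start. The level set flow $K_t$ is the largest weak set flow starting from
$W$. We use the following known results.

\begin{enumerate}[label=\textup{(F\arabic*)},leftmargin=*]
\item For two weak set flows, $e^{\Lambda t}$ times their distance is
nondecreasing, where $-\Lambda\leq0$ is a lower bound for the ambient Ricci
curvature \cite{HW23}.
\item One has $K_t=\{u\geq t\}$ for a continuous function
$u:W\to[0,\infty]$ that vanishes exactly on $\partial W$. There is a
relatively closed set $S\subset\{0<u<\infty\}$, of Hausdorff dimension at
most $n-1$ and disjoint from a neighborhood of $\partial W$, outside which
the finite level sets form a smooth mean curvature flow with
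$|\nabla u|=1/H>0$. Every tangent flow at a point of $S$ is a round cylinder
$\Sph^{n-j}\times\R^j$ of multiplicity one, with $0\leq j\leq n-1$.
\item If regular points $x_i$ converge to a point of $S$, then
$H(x_i)\to\infty$. The flows centered at $(x_i,u(x_i))$ and rescaled by
$H(x_i)$ subconverge, smoothly for times $\leq0$, to a convex noncollapsed
ancient flow in $\R^{n+1}$. The blow-down of such a limit is one of the
cylinders in (F2).
\end{enumerate}
Statements (F2) and (F3) are White's structure theory \cite{Wh00,Wh03}. They
hold in every dimension and every ambient manifold by \cite{HH18}. See also
\cite{HK17}.

\begin{proposition}[Existence]\label{prop:existence}
Let $X_0$ have positive scalar curvature, let $(W,F)$ be its filling, and
let $u$ be as in \textup{(F2)}. Then
\begin{equation*}
 u\leq T_0:=\frac n2\Bigl(\min_MH-n\kappa\Bigr)^{-2},
\end{equation*}
$H>n\kappa$ at all regular points, and $(W,F,u)$ is a $C^1$ mean curvature
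flow with singular set $S$.
\end{proposition}

\begin{proof}
By \eqref{eq:H}, $(\partial_t-\Delta)H\geq(H-n\kappa)^3/n$ wherever
$H\geq n\kappa$. Since $H\to\infty$ at $S$, the minimum principle applies on
the regular set. So $H-n\kappa$ is bounded below by the solution of
$\dot y=y^3/n$ with $y(0)=\min_MH-n\kappa$, which blows up at time $T_0$.
Hence the open set $\{T_0<u<\infty\}$ has no regular points, and it is
empty. Every component of $W$ meets $\partial W$, so $u\leq T_0$.

By (F3), $\nabla u$ extends continuously by zero across $S$. In a chart,
almost every line in a given direction misses $S$. Therefore $u\in C^1$, and
$du=0$ exactly on $S$.
\end{proof}

\subsection{Uniqueness}

Let $(W,F,v)$ be any $C^1$ mean curvature flow from an immersion with $H>0$.

\begin{lemma}\label{lem:isfilling}
The pair $(W,F)$ is a filling.
\end{lemma}

\begin{proof}
Where $dv=0$, the map $dF$ is invertible because $(F,v)$ is an immersion.
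Elsewhere the tangent space of the track is spanned by that of the time
slice and by $(-H\nu,1)$. So $dF$ is singular exactly where $H=0$. If this
happens somewhere, choose such a point with $v$ least. There $v>0$, the flow
is smooth nearby, and $H$ has a strict sign at earlier times. This
contradicts the strong maximum principle for \eqref{eq:H}. Give $W$ the
smooth structure pulled back by $F$. The normal $\nu$ points outward because
the initial velocity is $-H\nu$.
\end{proof}

Thus $v$ is a $C^1$ function on the Riemannian manifold $W$. Where
$\nabla v\neq0$ it is smooth, and its superlevel sets have boundary mean
curvature $1/|\nabla v|$. Let $h(s)$ denote the mean curvature of a sphere
of radius $s$ in $N$.

\begin{lemma}\label{lem:ball}
No critical point $p$ of $v$ lies in a closed geodesic ball, of positive
radius, that is contained in $\{v\geq v(p)\}$.
\end{lemma}

\begin{proof}
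\emph{Step 1.} Let $\overline B_r(o)$ be a ball in the interior of $W$, and
put $\mu(s)=\min_{\overline B_s(o)}v$. Suppose that all minimizers in
$\overline B_r(o)$ are critical points. We claim that $\mu$ is constant on
$[0,r+\eps]$ for some $\eps>0$.

A noncritical minimizer in $\overline B_s(o)$ lies on the sphere, where the
ball touches a superlevel set from inside. So $|\nabla v|\geq1/h(s)$ there.
For $s$ near $r$, all minimizers have small gradient, and hence they are all
critical. Thus the Lipschitz function $\mu$ has zero derivative near $r$.
The same reasoning applies at every $s\in(0,r)$ with $\mu(s)=\mu(r)$, since
its minimizers are minimizers for $r$. This proves the claim.

\emph{Step 2.} The function $v$ is constant near every interior local
minimum $p$. Indeed, let $\rho$ be small and $o\in B_\rho(p)$. All
minimizers in $\overline B_\rho(o)$ are local minima with value $v(p)$, so
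Step~1 gives $v(o)=v(p)$.

\emph{Step 3.} Suppose that a critical point $p$ lies in a ball as in the
statement. If $p$ lies on its boundary, pass to a smaller ball tangent at
$p$. Its minimizers are $p$ and local minima, so Step~1 shows that $p$ is a
local minimum. This is also true if $p$ is interior to the ball. By Step~2,
$v$ is constant near $p$.

The interior $G$ of $\{v=v(p)\}$ is therefore nonempty. Its closure misses
$\partial W$, so $G$ has a boundary point. Some small ball in $G$ then
touches $\partial G$, necessarily at a critical point. By the preceding
paragraph that point belongs to $G$, a contradiction.
\end{proof}

\begin{proposition}[Uniqueness]\label{prop:uniqueness}
The flow of Proposition~\ref{prop:existence} is the only $C^1$ mean
curvature flow from $X_0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:isfilling} and Proposition~\ref{prop:filling}, any other
flow has the form $(W,F,v)$ with the same $(W,F)$. Let $K'_t=\{v\geq t\}$,
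and let $L_t$ be the union of $\{v\leq t\}$ and the complement of $W$. We
claim that both are weak set flows.

Suppose a strict barrier $D_t$ first meets one of them at time $t_0>0$, at a
point $p$. Then $v(p)=t_0$. If $\nabla v(p)\neq0$, this contradicts the
comparison principle for smooth hypersurfaces. So $\nabla v(p)=0$. In the
case of $L_t$, we have $p\in D_{t_0}\subset\{v\geq t_0\}$, which contradicts
Lemma~\ref{lem:ball}. In the case of $K'_t$, there are points $p_t\in D_t$,
$t<t_0$, with $\dist(p_t,p)=O(t_0-t)$. Then $v(p_t)=t_0-o(t_0-t)>t$ for $t$
near $t_0$, so the contact was not the first. This proves the claim.

Maximality gives $K'_t\subset K_t$, that is, $v\leq u$. For $\delta>0$ the
sets $K_\delta$ and $L_0$ are disjoint. By (F1),
$K_{t+\delta}\subset\{v>t\}$ for all $t\geq0$. Letting $\delta\to0$ gives
$u\leq v$.
\end{proof}

\begin{proposition}[Sharpness]\label{prop:sharp}
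For every $\eps>0$ there is a closed connected immersion into $N$, with
$H>n\kappa$ and $\Scal>-\eps H^2$, from which no $C^1$ mean curvature flow
starts.
\end{proposition}

\begin{proof}
Let $U\cong\Sph^{n-1}\times D^2$ be the tube of small radius $r$ about a
round $(n-1)$-sphere. On $\partial U$ we have $H=r^{-1}+O(1)$ and
$\Scal=O(r^{-1})$. Let $X_0$ be the double cover of $\partial U$ given by the
connected double cover of $\partial D^2$. A filling would have no preimages
outside $U$ and two inside, so it would be a double cover of $U$. Such a
cover is trivial over $\partial D^2$, a contradiction. Now apply
Lemma~\ref{lem:isfilling}.
\end{proof}

\section{Preservation through singularities}\label{sec:preservation}

Let $(W,F,u)$ be the flow constructed above, and assume $\CC_{m,\tau}>0$
initially. The set $S$ is compact. Let $S_d\subset S$ consist of the points
with a tangent flow $\Sph^{n-j}\times\R^j$, $j\leq d$. Let $\widehat\Gamma$
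be the set of symmetric bilinear forms on $\R^{n+1}$ whose restriction to
every hyperplane lies in $\Gamma$. It is an open convex cone.

\begin{lemma}\label{lem:near}
There are a constant $\alpha_*>0$ and a compact convex $O(n+1)$-invariant
set $\BB\subset\widehat\Gamma$ with the following property. Every $p\in S_d$
has a neighborhood in $W$ at whose regular points
\begin{equation*}
 -\nabla^2u\in\BB\qquad\text{and}\qquad A\in\KK_{\alpha_*}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\Theta_j$ be the entropy of $\Sph^{n-j}\times\R^j$. It is strictly
increasing in $j$ \cite{St94}. Let $\mathcal F$ be the family of all pointed
limits in (F3) with entropy at most $\Theta_d$. It is compact, by (F3), a
diagonal argument and the lower semicontinuity of entropy. By Huisken's
monotonicity formula, the entropy of a limit at $p$ is at most the Gaussian
density at $p$. So all limits at points of $S_d$ belong to $\mathcal F$.

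Take a flow in $\mathcal F$, and let $k$ be the nullity of its second
fundamental form at the base point. By the strong maximum principle
\cite{Ha86} the flow splits off $\R^k$. So does its blow-down, and the
entropy bound gives $k\leq d$. If $k=d$, the other factor has a sphere as
blow-down. It is then compact and convex, and it shrinks to a round point.
The monotonicity formula makes it a shrinking round sphere.

The arrival time $u_\infty$ of a convex ancient flow is concave
\cite[Proposition~3.2]{BLL23}. Thus $Q=-D^2u_\infty\geq0$ at the base point.
The restriction of $Q$ to the tangent space of the time slice is $A/H$, so
$\operatorname{rank}Q\geq n-k$. If $k=d$, the flow is a shrinking cylinder
and $\operatorname{rank}Q=n+1-d$. In all cases $\dim\ker Q\leq d$. Hence
$Q\in\widehat\Gamma$ by Lemma~\ref{lem:cone}.

At a regular point, $\nabla^2u$ is determined by the scale-invariant
quantities $A/H$, $\nabla H/H^2$ and $\partial_tH/H^3$. So it passes to the
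limits in (F3), and the forms $Q$ arising from $\mathcal F$ make up a compact
subset of $\widehat\Gamma$. Let $\BB\subset\widehat\Gamma$ be a compact
convex invariant neighborhood of this subset. The first assertion follows
from (F3) by contradiction.

Where $-\nabla^2u\in\BB$, the matrix $A/H$ lies in a fixed compact subset of
$\Gamma$. So $P_I^0\geq2\alpha_*H^2+\alpha_*H(\lambda_n-\lambda_1)$ for a
fixed $\alpha_*>0$. Since $H\to\infty$ at $p$, the second assertion follows
from \eqref{eq:P}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Existence and uniqueness are Propositions~\ref{prop:existence}
and~\ref{prop:uniqueness}. Choose $0<\alpha\leq\alpha_*$ such that
$A\in\KK_\alpha$ on the initial hypersurface. Let $T$ be the supremum of the
times $t\geq0$ such that $A\in\KK_\alpha$ at all regular points with $u<t$.
Suppose $T<\infty$.

Let $p\in S$ with $u(p)\leq T$. Its tangent cylinder is a smooth limit of
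rescaled earlier time slices. So it satisfies
$P_I^0\geq\alpha H(\lambda_n-\lambda_1)$ for all $I$. If $j\geq1$ the
right-hand side is positive, and Lemma~\ref{lem:cone} gives $j\leq d$. Thus
$S\cap\{u\leq T\}\subset S_d$.

By Lemma~\ref{lem:near}, this compact set has an open neighborhood $U$ at
whose regular points $A\in\KK_\alpha$. For small $\delta>0$ we have
$S\cap\{u\leq T+\delta\}\subset U$. On the regular part of
$\{u\leq T+\delta\}$ put $f=\dist(A,\KK_\alpha)$. This function vanishes at
time zero, and its support lies in the compact regular set
$\{u\leq T+\delta\}\setminus U$. By \eqref{eq:A} and Lemma~\ref{lem:ode},
the pointwise argument in Hamilton's maximum principle \cite{Ha86} gives
$(\partial_t-\Delta)f\leq Lf$ in the barrier sense on $\{f>0\}$, for some
constant $L$. So $e^{-(L+1)t}f$ has no positive maximum, and $f=0$. This
contradicts the definition of $T$.

Hence $A\in\KK_\alpha$ at all regular points, and $S=S_d$. At a nonumbilic
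point the pinching gives $P_I>0$. At an umbilic point the same follows from
$H>n\kappa$. Finally, all singular tangent flows are shrinking cylinders
with axes of dimension at most $d$. White's stratification theorem
\cite{Wh97} then bounds the parabolic dimension of $S$ by $d$.
\end{proof}

The next proposition is the smoothing of \cite{BSW26}, with the intrinsic
curvature condition added.

\begin{proposition}\label{prop:morse}
For every neighborhood $U$ of $S$ there is a Morse function $\tilde u$ on
$W$, equal to $u$ outside $U$ and near $\partial W$, with the following
properties. Its level sets satisfy $\CC_{m,\tau}>0$ at all noncritical
points, and every critical point of $-\tilde u$ has index at most $d$.
\end{proposition}

\begin{proof}
Let $\BB'\subset\widehat\Gamma$ be a compact invariant neighborhood of
$\BB$. Choose $\eta>0$ such that $P_I^0>4\eta^2c_{m,\tau}\kappa^2$ for all
restrictions of elements of $\BB'$ to hyperplanes. Shrink $U$ so that its
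closure misses $\partial W$, $|\nabla u|<\eta$ on $U$, and
$-\nabla^2u\in\BB$ on $U\setminus S$. Since $\dim S\leq n-1$, the function
$u$ is $C^{1,1}$ on $U$.

Let $\chi$ be a cutoff function supported in $U$ and equal to one near $S$.
Mollify $u$ in charts and patch with a partition of unity. Since $\BB$ is
convex, this gives smooth functions $u_i$ with $u_i\to u$ in $C^1$ and
$\dist(-\nabla^2u_i,\BB)\to0$ uniformly on $\operatorname{supp}\chi$. The
function $\chi u_i+(1-\chi)u$ is smooth, with Hessian
$\chi\nabla^2u_i+(1-\chi)\nabla^2u+o(1)$. Take $i$ large, and make a
$C^2$-small perturbation supported in $U$. We obtain a Morse function
$\tilde u$ with $-\nabla^2\tilde u\in\BB'$ and $|\nabla\tilde u|<2\eta$ on
$U$.

The second fundamental form of a level set is the restriction of
$-\nabla^2\tilde u/|\nabla\tilde u|$. So $P_I>0$ in $U$ by the choice of
$\eta$, and outside $U$ by Theorem~\ref{thm:flow}. A subspace of dimension
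$d+1$ lies in a hyperplane. By Lemma~\ref{lem:cone}, no element of
$\widehat\Gamma$ is nonpositive on it. This bounds the indices.
\end{proof}

\section{Convergence of surgically modified flows}\label{sec:surgery}

A \emph{flow with surgery at scale $\eps$} is a finite succession of smooth
mean curvature flows of closed immersed hypersurfaces of positive scalar
curvature. It continues until nothing is left. At the transition times two
operations are allowed:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item the standard replacement of \cite[Section~3]{HS09} and
\cite[Section~5]{LWZ26}, on a neck of radius $r\leq\eps$;
\item the deletion of a component on which $H\geq1/\eps$.
\end{enumerate}
We use three features of (a). The neck is close to a round cylinder near
each cap and on each piece of length $20r$. The two new caps lie in the
solid tube that it spans. The neck extends for a length $10r$ beyond the
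changed region.

\begin{theorem}\label{thm:surgery}
Let $X_0$ have positive scalar curvature, and let $(W,F,u)$ be its $C^1$
flow. There is a constant $C=C(X_0)$ such that the following holds for small
$\eps$. For every flow with surgery at scale $\eps$ from $X_0$, the fillings
$W_t^\eps$ of its time slices embed in $W$, compatibly with $F$, and
\begin{equation*}
 \{u\geq t+C\eps\}\subset W^\eps_t\subset\{u\geq t\}
 \qquad\text{for all }t\geq0.
\end{equation*}
\end{theorem}

\begin{proof}
Let $W^-$ and $W^+$ be the fillings before and after one operation. We claim
that $W^+$ embeds in $W^-$ and contains every ball of radius $2n\eps$ in
$W^-$.

In case (b), uniqueness of fillings shows that $W^-$ is the disjoint union
of $W^+$ and the filling of the deleted component. A largest ball in the
latter touches its boundary, so its radius $\rho$ satisfies
$1/\eps\leq h(\rho)\leq n/\rho+n\kappa$. Hence $\rho<2n\eps$ for small
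$\eps$.

In case (a), let $R$ be the part of the solid tube between the two caps.
Attaching $R$ to $W^+$ along the caps gives a filling of the old
hypersurface. By uniqueness, $W^-=W^+\cup R$. Now slide a totally geodesic
cross-section of the tube from $R$ toward either end of the neck. Its lift
to $W^-$ cannot touch $\partial W^-$ at an interior point, because $H>0$. So
the solid tube lifts to $W^-$ up to a distance $5r$ from $R$, and its lateral
boundary lies in $\partial W^-$. A ball of radius $2r$ in $W^-$ that met $R$
would lie in this tube, which is impossible. Larger balls are unions of
balls of radius $2r$, so the claim follows.

Between operations, the boundary of the filling moves inward by smooth
embedded mean curvature flow. So all $W_t^\eps$ embed in $W$, and the
maximality of the level set flow gives $W_t^\eps\subset K_t$.

Since $u$ is Lipschitz, $\dist(K_\delta,\partial W)\geq c\delta$ for some
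$c>0$. Take $\delta=C\eps$ with $cCe^{-\Lambda T_0}>2n$. We claim that for
$t\leq T_0$ the open neighborhood of $K_{t+\delta}$ of radius
$c\delta e^{-\Lambda t}$ lies in $W_t^\eps$. By (F1) this persists along
smooth intervals. It persists across operations because the neighborhood is
a union of balls of radius $2n\eps$. For $t>T_0$ the set $K_{t+\delta}$ is
empty.
\end{proof}

\section{Topology and proof of the classification}\label{sec:topology}

\begin{lemma}[Thin handles]\label{lem:handle}
Let $\Omega$ be a compact smooth domain in the interior of a flat
$(n+1)$-manifold, with $A\in\Gamma$ on $\partial\Omega$. Let $D$ be an
embedded $j$-disc, $1\leq j\leq d$, that meets $\Omega$ transversally and
exactly in $\partial D$. Then $\Omega\cup D$ can be thickened to a smooth
domain, isotopic to $\Omega$ with a handle of core $D$, whose boundary has
$A\in\Gamma$.
\end{lemma}

\begin{proof}
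After an isotopy, $D$ consists of normal segments of $\partial\Omega$ near
$\partial D$. Extend these a little into $\Omega$. Let $s$ be the signed
distance to $\partial\Omega$, positive outside, and let $r$ be the distance
to the extended disc. Then $r\nabla^2r=\Pi+O(r)$, where $\Pi$ is the
projection onto the $n-j$ angular directions. Near $\partial D$, both
$\langle\nabla r,\nabla s\rangle$ and $\Pi\nabla s$ are $O(r)$.

Let $\gamma$ be a curve in the $(r,s)$-plane, with unit normal $(b,a)$,
$a,b\geq0$, and curvature $k$. Where $a>0$ we have $k=db/dr$. Up to a
positive factor, the second fundamental form of the hypersurface
$\{(r,s)\in\gamma\}$ is the restriction to its tangent space of
\begin{equation*}
 a\nabla^2s+\bigl(b\nabla^2r+k\,\omega\otimes\omega\bigr),
 \qquad\omega=a\,dr-b\,ds.
\end{equation*}
By Lemma~\ref{lem:cone} there is $\theta>0$ such that $\Gamma$ contains the
matrices with eigenvalues $-2\theta$, $0$ and $1$ of multiplicities $1$,
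$j-1$ and $n-j$. Suppose that
\begin{equation}\label{eq:bending}
 k\geq-2\theta b/r.
\end{equation}
On the tangent space, the term in parentheses is then at least $b/r$ times
such a matrix, up to a relative error $O(r)$.

Choose $b_0>0$ small, then $r_0>0$ small, and consider points with
$r,|s|\leq r_0$. If $b\leq b_0$, the tangent space is close to one of
$\partial\Omega$. The first term then lies in $\Gamma$ and the second in
$\overline\Gamma$. If $b\geq b_0$, the first term is part of the relative
error $O(r)$. In both cases $A\in\Gamma$.

For $\eps\ll r_0$ define $f$ on $[\eps,r_0]$ by
\begin{equation*}
 b=(\eps/r)^\theta,\qquad f'=-\frac b{\sqrt{1-b^2}},\qquad f(r_0)=0.
\end{equation*}
The graph $s=f(r)$ has $k=-\theta b/r$. As $\eps\to0$, $f$ tends to zero
uniformly, and in $C^2$ on $[r_0/2,r_0]$. At $r=\eps$ the graph is tangent to
the vertical half-line above it. Continue it by this half-line and smooth
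the $C^{1,1}$ junction. The spare factor two keeps \eqref{eq:bending} valid.
Cut off $f$ on $[r_0/2,r_0]$, where the hypersurface is $C^2$-close to
$\partial\Omega$. Along the rest of $D$ use the tube $r=\eps$, on which
$\eps A=\Pi+O(\eps)\in\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:topology}]
Suppose $M$ immerses with $\CC_{m,\tau}>0$. Its filling $W$ is
parallelizable, because it immerses in $N$ in codimension zero. The function
$-\tilde u$ of Proposition~\ref{prop:morse} is constant on $\partial W$ and
increases outward there. It gives a handle decomposition of $W$ with indices
at most $d$.

Conversely, let $M=\partial W$, where $W$ is parallelizable and has such a
decomposition. We may assume that $W$ is connected. By Hirsch's theorem
\cite{Hi61}, $W$ immerses in $\R^{n+1}$. Give it the induced flat metric,
and push the handle decomposition into the interior. After an isotopy the
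$0$-handles are small round balls. Apply Lemma~\ref{lem:handle} to the core
of each further handle in turn. At each step, extend the isotopy to $W$ so
that it carries the later handles along. We obtain a domain diffeomorphic to
$W$ whose boundary has $A\in\Gamma$. This is an immersion $Y:M\to\R^{n+1}$
with all $P_I^0>0$.

Identify $\R^{n+1}$ with $T_oN$. The immersion $\exp_o(\rho Y)$ satisfies
$P_I=\rho^{-2}(P_I^0+o(1))$ as $\rho\to0$. So it has $\CC_{m,\tau}>0$ for
small $\rho$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spheres}]
(a) For scalar curvature, $d=n-2$. Necessity follows from
Theorem~\ref{thm:topology}. Conversely, let $M=\partial W$ with $W$
parallelizable. Framed surgery in the interior makes $W$ two-connected
\cite{KM63}. Since $M$ is simply connected, the pair $(W,M)$ is then
two-connected. As $\dim W\geq6$, the manifold $W$ is obtained from a collar
of $M$ by attaching handles of index at least three \cite{Wa71}. The dual
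handles have index at most $n-2$, so Theorem~\ref{thm:topology} applies.

(b) Let $M$ be a homotopy sphere with such an immersion, and let $W$ be its
filling. Since $d\leq n-2$, $W$ is simply connected. If $2d\leq n$, then for
$1\leq i\leq d$,
\begin{equation*}
 H_i(W)\cong H_i(W,M)\cong H^{n+1-i}(W)=0,
\end{equation*}
because $W$ has the homotopy type of a $d$-complex. So $W$ is contractible,
and it is a disc by the $h$-cobordism theorem \cite{Sm62}.

Now let $2d>n$, and suppose $M$ bounds a parallelizable manifold. If $n$ is
even, $M$ is the standard sphere \cite{KM63}. If $n=2k-1$, then $M$ bounds a
$(k-1)$-connected parallelizable manifold \cite{KM63}. This has a
decomposition with handles of indices $0$ and $k$ only \cite{Sm62}. Since
$k\leq d$, Theorem~\ref{thm:topology} gives the immersion.
\end{proof}

\end{document}
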